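# Why Brill–Noether sheaves have small stalks, and the moments of class group L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract**: For curves of fixed degree over the projective line we prove that the Brill–Noether sheaf of highest weight $\lambda$ has no cohomology in a range of degrees linear in $|\lambda|$, provided the entries of $\lambda$ are bounded. We deduce the asymptotic formula of Conrey, Farmer, Keating, Rubinstein and Snaith for all moments of class group $L$-functions over a fixed finite field, large in terms of the moment and the degree. The formula has a power saving. It holds for each individual primitive extension of $\mathbb F_q(t)$ of degree prime to $q$, uniformly in the shifts and in a twist by an arbitrary divisor class.

## 1 Introduction

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbb F_q$. Put $N=2g-2$ and $\Lambda=\overline{\mathbb Q}_l\cong\mathbb C$. Under convolution on the Picard variety, the perverse sheaf $\delta_C$ generates a Tannakian category. By Weissauer [BN], [We], its group, suitably normalized, is $Sp(N)$ for hyperelliptic curves and $Sl(N)$ otherwise. So every highest weight $\lambda$ gives a simple perverse sheaf $\delta_\lambda$, the *Brill–Noether sheaf*. For fundamental weights its stalks are described by classical Brill–Noether theory. As is pointed out in [We], the other $\delta_\lambda$ are much harder to understand.

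These other sheaves govern the $L$-functions of unramified characters of $C$. By the Fourier transform of [We, §7], Frobenius traces on their stalks are the Weyl sums for the zeros of these $L$-functions. In the limit $q\to\infty$ it suffices to know the Tannaka group; see [FFK]. For fixed $q$ and $g\to\infty$ one needs the stalks to vanish in a range of degrees growing linearly with $g$. We prove this vanishing.

*The setting.* Fix $d\ge2$ and $k\ge1$. Let $\pi:C\to\mathbb P^1$ have degree $d$, prime to $q$. We assume that $\pi$ is *primitive*: there is no field strictly between $\overline{\mathbb F}_q(t)$ and $\overline{\mathbb F}_q(C)$. This holds whenever $d$ is prime or the geometric monodromy group is $S_d$. Let $H=\pi^*\mathcal O(1)$ and $X=\mathrm{Pic}(C)/\mathbb ZH$. We regard the $\delta_\lambda$ as sheaves on $X$. Here $\lambda$ is a dominant weight of $Sp(N)$ if $d=2$, and of $Gl(N)$ if $d\ge3$. Put $|\lambda|=\sum|\lambda_i|$.

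**Theorem 1.** *There are $c>0$ and $g_0$, depending only on $d$ and $k$, with the following property. Suppose $g\ge g_0$ and $|\lambda_i|\le k$ for all $i$. If $d\ge3$, suppose also $\sum\lambda_i=0$. Then*
$$\mathcal H^{-j}(\delta_\lambda)=0\qquad\text{for all } j<c|\lambda|-1 .$$

*Moments.* Let $\Omega$ be the group of unitary characters of $\mathrm{Pic}(C)(\mathbb F_q)$, required to be trivial on $H$ if $d=2$. Give it Haar measure of mass one. For $d=2$ with $\infty$ inert, $\Omega$ is the character group of the ideal class group. Let $\Omega'$ consist of the characters that are nontrivial on $\mathrm{Pic}^0$. Write
$$L(z,\chi)=\sum_{D\ge0}\chi(D)\,(z/\sqrt q)^{\deg D},$$
so that $z=1$ is the central point. For $a\in\mathrm{Pic}^0(C)(\mathbb F_q)$ put
$$\mathcal M_a(z)=\int_{\Omega'}\overline\chi(a)\prod_{i=1}^kL(z_i,\chi)\,d\chi\qquad(d=2),$$
$$\mathcal M_a(z)=\int_{\Omega'}\overline\chi(a)\prod_{i=1}^kL(z_i,\chi)L(z_{k+i},\overline\chi)\,d\chi\qquad(d\ge3).$$

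To treat both cases together we use the following notation.

| | $d=2$ | $d\ge3$ |
|---|---|---|
| $\tilde C$ | $C$ | $C\sqcup C$ |
| $\sigma$ | hyperelliptic involution | exchange of the two copies |
| $\mathfrak g$ | $\mathfrak{sp}_{2k}$ | $\mathfrak{sl}_{2k}$ |
| $\mathcal W$ | permutations and inversions of the $z_i$ | permutations of $z_1,\dots,z_k,z_{k+1}^{-1},\dots,z_{2k}^{-1}$ |
| $\mathcal W_0$ | $S_k$ | $S_k\times S_k$ |
| $\mathcal D(z)$ | $\prod_{i\le j}(1-z_iz_j)$ | $\prod_{i\le k<j}(1-z_iz_j)$ |

A *tuple* $y=(y_1,\dots,y_k)$ consists of effective divisors on $\tilde C$. Its degrees on the components of $\tilde C$ define a monomial $z^y$, of total degree $|y|$. Let $D(y)$ be the divisor $\sum y_i$ on $C$, where points of the second copy count negatively. Divisors of the form $\pi^*D'$ are called *pullbacks*.

For $a\in X$ let $A$ be an effective divisor of least degree in the class $a$. Then $\deg A<g+d$. If $a$ is rational we choose $A$ rational, and we define the diagonal series
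$$\mathcal E_a(z)=\sum_y q^{-|y|/2}z^y .$$
The sum runs over rational tuples for which $D(y)-A$ is a pullback, with $\deg D(y)=0$ if $d\ge3$. For large $q$, the product $\mathcal D\mathcal E_a$ is holomorphic for $|z_i|\le q^{1/8}$ (section 9). Write $z^{1-g}=\prod_i z_i^{1-g}$. Our main result is

**Theorem 2.** *There are $q_0$, $g_0$ and $\delta>0$, depending only on $d$ and $k$, such that for $q\ge q_0$, $g\ge g_0$, all $a\in\mathrm{Pic}^0(C)(\mathbb F_q)$ and all $z$ with $|z_i|=1$,*
$$z^{1-g}\mathcal M_a(z)=\sum_{w\in\mathcal W/\mathcal W_0}w\bigl(z^{1-g}\mathcal E_a(z)\bigr)+O(q^{-\delta g}).$$

The poles on the right cancel. For $a=0$ this is the formula given by the recipe of [CFKRS], with all lower order terms. Its leading term is that of Keating and Snaith [KS].

**Corollary 1.** *Under the same assumptions put $\mathfrak e=(\mathcal D\mathcal E_0)(1)$. Then $|\log\mathfrak e|=O(\log\log g)$, and up to a factor $1+O((\log g)^{O(1)}/g)$ the central moment $\mathcal M_0(1)$ equals*
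$$\mathfrak e\,N^{k(k+1)/2}\prod_{j=1}^k\frac{j!}{(2j)!}\quad(d=2),\qquad\qquad \mathfrak e\,N^{k^2}\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}\quad(d\ge3).$$
*Moreover $\mathcal M_a(1)=O\bigl(q^{-\delta\deg A}\mathcal M_0(1)\bigr)$ for every class $a$.*

*Earlier work.* For imaginary quadratic number fields the second moment was evaluated by Duke, Friedlander and Iwaniec [DFI]. To our knowledge no higher moment is known there. For $d=k=2$, the decay in $a$ is an Eisenstein form of the mixing conjecture of Michel and Venkatesh [MV]. Over function fields that conjecture was treated by Shende and Tsimerman [ST] and Sawin [S2], using intersections of two translated theta loci. All moments of quadratic Dirichlet $L$-functions, where one averages over the curve, were obtained for large fixed $q$ in [BDPW] and [MPPRW]. In theorem 2 there is no average over the curve. The passage from a vanishing theorem to the recipe is Sawin's idea [S1]; for the family treated there, the vanishing is a hypothesis.

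*The method.* The top cohomology of a stalk of $\delta_\lambda$ is computed by a perverse sheaf on the space of holomorphic differentials $\xi$. Once all $\lambda$ are assembled, this sheaf is a tensor product over the zeros of $\xi$. A simple zero contributes $\wedge^k\Lambda^{2k}$. Collisions of zeros impose relations, and Weissauer's determination of the Tannaka group forces these relations to cut out a Grassmannian (the Lagrangian one for $d=2$). An induction along their syzygies gives theorem 1. In spirit this is a homological stability argument like those of [EVW] and [MPPRW], carried out on a single curve.

Sections 2 to 6 construct the sheaf and describe it locally. Section 7 proves theorem 1. Section 8 bounds Betti numbers, and section 9 proves theorem 2 and its corollary. The appendix contains two general facts.

All constants depend only on $d$ and $k$. The constant $\varepsilon>0$ is sufficiently small and $g$ is sufficiently large. In sections 2 to 8 we work over $\overline{\mathbb F}_q$, of characteristic $p$, and omit Tate twists.

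## 2 Brill–Noether sheaves

Let $\alpha(y)\in X$ be the class of $D(y)$, and put $\mathbb V=\alpha_*\Lambda_{\tilde C}[1]$. This is $\delta_C$ for $d=2$ and $\delta_C\oplus\delta_C^\vee$ for $d\ge3$. Since $\alpha(x+\sigma x)=0$, adding the pair $(x,\sigma x)$ gives a correspondence over $X$,
$$\tilde C^n\longleftarrow\tilde C^n\times\tilde C\longrightarrow\tilde C^{n+2}.$$
Pullback followed by the Gysin map defines *creation* $\mathbb V^{*n}\to\mathbb V^{*(n+2)}$. Restriction followed by the trace defines *annihilation*. These are the coevaluation and evaluation of a symplectic self-duality of $\mathbb V$.

Put
$$K=\bigoplus_n\wedge^n(\Lambda^k\otimes\mathbb V).$$
This is the direct image under $\alpha$ of $\Lambda[\,|y|\,]$ on the space of tuples. For $d\ge3$ we keep only the components with $|\deg D(y)|<N/2$. We call $n=|y|$ the *degree*. Creation and annihilation generate an action of $\mathfrak g$ on $K$, and up to an additive constant the degree is given by an element of $\mathfrak g$.

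By [BN], $K$ is the sum of a perverse sheaf $P$ without constant constituents and of shifts of constant sheaves on components of $X$. For $d\ge3$ the curve is not hyperelliptic, by lemma 2 below. Weissauer's theorem and skew Howe duality [H, §§3.8, 4.1] therefore give
$$P=\bigoplus_\lambda U_\lambda\otimes\delta_\lambda .\tag{1}$$
Here $|\lambda_i|\le k$, and $|\sum\lambda_i|<N/2$ if $d\ge3$. Each $U_\lambda$ is an irreducible $\mathfrak g$-module. Call the least degree occurring in an irreducible graded $\mathfrak g$-module its *level*. Then $U_\lambda$ has level $|\lambda|$. The only skyscraper sheaf in (1) is the one with $\lambda=0$.

Put $Q=\wedge^k\Lambda^{2k}=\bigoplus_m\wedge^m\Lambda^k\otimes\wedge^m\Lambda^k$, with the $m$-th summand in degree $2m$. Let $\bar N=g-1$ for $d=2$ and $\bar N=N$ for $d\ge3$. Then $U_0$ has highest weight $\bar N\omega_k$.

## 3 Microlocalization

Fix a nontrivial additive character $\psi$. For a function $F$ on a variety and a complex $\mathcal P$, let $\Phi_F(\mathcal P)$ be the nearby cycles of $\mathcal P\otimes\mathcal L_\psi(F/t)$ at $t=0$. This functor is perverse exact, commutes with smooth pullback and proper direct image, and satisfies the Künneth formula [I, §4]
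$$\Phi_{F_1+F_2}(\mathcal P_1\boxtimes\mathcal P_2)=\Phi_{F_1}(\mathcal P_1)\boxtimes\Phi_{F_2}(\mathcal P_2).$$
Also $\Phi_F(\Lambda)=0$ wherever $F$ is smooth [KL, 2.4.4].

Let $W=H^0(C,\Omega^1_C)$ and $W^\times=W\setminus\{0\}$. Choose an étale map $u$ from a neighbourhood of $0\in X$ to $W^*$, with $u^{-1}(0)=\{0\}$ and $du_0=\mathrm{id}$. For $a\in X$ put
$$F(x,\xi)=\langle\xi,u(x-a)\rangle .$$
If $\mathcal P$ comes from $X$, then $\Phi_F(\mathcal P)$ is supported on $\{a\}\times W$, because for $x\ne a$ the function $F$ can serve as a coordinate on $W$. Let $\mu_a(\mathcal P)$ be its restriction to $W^\times$. The functor $\mu_a[g]$ is perverse exact and kills constant sheaves.

A complex on a $\mathbb G_m$-torsor is *monodromic* if its cohomology is lisse and tame along the fibres. We use the following results of Verdier [V].

- The specialization of a complex to a normal cone is monodromic. It has the same $*$-restriction and $!$-restriction to the zero section as the original complex has to the subvariety.
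- For a monodromic complex on a cone, these two restrictions are its two direct images to the base. In particular, direct image from a $\mathbb G_m$-torsor commutes with base change for monodromic complexes.
- Monodromy in this sense is preserved by the usual operations along equivariant maps of torsors.

**Lemma 1.** *For a perverse sheaf $\mathcal P$ on $X$, the complex $\mu_a(\mathcal P)$ is monodromic, and*
$$H^j(i_a^!\mathcal P)\cong H^j(W^\times,\mu_a(\mathcal P))\qquad\text{for } j<g-1 .$$

*Proof.* Let $\iota$ be the inclusion of $W$ in its projective completion, and put $\mathcal N=\mathcal P\otimes\mathcal L_\psi(F)$. The map $(\xi,t)\mapsto[\xi:t]$ identifies $\mu_a(\mathcal P)$ with the specialization of $R\iota_*\mathcal N$ along the hyperplane at infinity, away from the zero section. So it is monodromic, and its cohomology is that of the restriction of $R\iota_*\mathcal N$ to this hyperplane.

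The direct image of $\mathcal N$ to $X$ with compact supports is $i_a^*\mathcal P[-2g]$. By duality the ordinary direct image is $i_a^!\mathcal P$. We obtain a triangle
$$i_a^*\mathcal P[-2g]\to i_a^!\mathcal P\to R\Gamma(W^\times,\mu_a(\mathcal P)),$$
whose first term lies in degrees $\ge g$. ∎

Let $Z_\xi$ be the divisor of $\xi$ on $\tilde C$. It is $\sigma$-stable of degree $2\bar N$. Pulled back to the space of tuples, $F$ is singular at $(y,\xi)$ exactly when
$$\alpha(y)=a\qquad\text{and}\qquad y_i\le Z_\xi\ \text{ for all } i .$$
We then call $y$ *critical* for $\xi$. Thus $\mu_a(K)$ is the direct image of a complex supported on the critical pairs, and these are finite over $W^\times$.

We often use the following standard estimate. If $\mathcal P\in{}^pD^{\ge m}$ and $Z$ is closed, then cohomology with supports in $Z$ vanishes in degrees below $m-\dim Z$.

## 4 Special divisors

**Lemma 2.** *Let $M$ be an effective divisor on $C$.*

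1. *If $\deg M\le g/d$, every function with poles bounded by $M$ comes from $\mathbb P^1$. Hence $M$ imposes $\deg M-\deg M'$ conditions on $W$, where $M'$ is the largest divisor with $\pi^*M'\le M$.*
2. *If $d\ge3$ and $\deg M\le g-1$, then $h^0(M)-1\le(\deg M+1)/3$.*

*Proof.* A function $f$ not coming from $\mathbb P^1$ generates the function field together with $t$. The Castelnuovo–Severi inequality [St, 3.11.3] gives $g\le(d-1)(\deg f-1)$. This proves 1.

For 2, suppose $h^0(M)\ge2$, and let $m$ be the degree of the map defined by $|M|$ onto its image. If $m\ge3$ the claim is clear. If $m=1$ it follows from Castelnuovo's genus bound, which holds in every characteristic [R]. If $m=2$, the image has genus $g'$ with $g\le2g'+d-1$, by primitivity and Castelnuovo–Severi. Clifford's theorem then applies on the normalized image and gives $h^0(M)-1\le\deg M/4$. ∎

Let $\bar Z_\xi$ be the divisor $\frac12\pi_*Z_\xi$ on $\mathbb P^1$, of degree $\bar N$. A point of $\bar Z_\xi$ is *regular* if it has multiplicity one and is not a branch point of $\pi$. The zeros above it are also called regular. They are simple and form one pair $\{x,\sigma x\}$.

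**Lemma 3.** *Let $a\in X$ and $3\le R\le\varepsilon g$. There is an open cone $W^\circ\subset W^\times$, with complement of codimension at least $R$, such that for $\xi\in W^\circ$:*

1. *the irregular part of $\bar Z_\xi$ has degree at most $9R$;*
2. *if $y$ is critical for $\xi$, then $D(y)-A$ is a pullback and $\deg A=O(R)$.*

*Proof.* For $d=2$, assertion 1 is clear because $\bar Z_\xi$ runs over all effective divisors of degree $g-1$. Let $d\ge3$. If 1 fails, $\mathrm{div}\,\xi$ contains a sum of $3R$ pieces, each either a point in a branch fibre or a divisor of degree two in one fibre. By lemma 2, this sum imposes at least two thirds of its degree in conditions. Only pieces of the second kind move, with one parameter each. So the codimension is at least $R$.

For 2, let $\Xi$ be an irreducible family of critical pairs $(y,[\xi])$ satisfying 1, of dimension at least $g-1-R$. It suffices to show that some member satisfies 2. We repeatedly *freeze* zeros, that is, pass to a subfamily on which they are constant. Freezing $m$ zeros costs at most $m$ dimensions.

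First freeze the irregular zeros. Order the remaining ones as $x_1,\dots,x_s\in C$, taking one from each pair if $d=2$. After shrinking, we obtain a smooth subvariety of $C^s$ of dimension at least $g-1-r$, where $r=O(R)$. On it the class of $\sum n_ix_i$ is constant. Here $n_i\in[-k,k]$ is the multiplicity of $y$ at $x_i$ minus that at $\sigma x_i$. Let $\mathcal T\subset\bigoplus T_{x_i}C$ be a tangent space.

*The case $d=2$.* Suppose the $n_i$ are not all zero. Divide them by their greatest common divisor to get $m_i$. The class of $\sum m_ix_i$ is still constant. The Abel–Jacobi differential is injective on $\bigoplus T_{x_i}C$, so the coordinates with $p\nmid m_i$ vanish on $\mathcal T$. There are therefore at most $r$ such indices. Freeze them.

*The case $d\ge3$.* Suppose the $n_i$ are not all equal. The class of $\sum x_i$ is constant too. Subtracting $n_1$ and dividing, we get a constant class $\sum m_ix_i$ whose coefficients are not all congruent modulo $p$. Let $\mathbf m$ be the corresponding diagonal operator. Both $\mathcal T$ and $\mathbf m\mathcal T$ lie in the kernel of the Abel–Jacobi differential, which has dimension at most $g-1$. Hence
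$$\mathcal T'=\{v:\ \mathbf m^jv\in\mathcal T\text{ for }0\le j<2k\}$$
has dimension at least $g-1-2kr$. Since $\mathbf m$ has at most $2k+1$ eigenvalues, its spectral projectors map $\mathcal T'$ into that kernel.

Let $M$ be the sum of the $x_i$ belonging to an eigenvalue of least multiplicity, and $M'$ the sum of the others. Then $\deg M\le g-1$ and
$$(h^0(M)-1)+(h^0(M')-1)\ge g-1-2kr .$$
As $h^0(M')\le h^1(M)$, Riemann–Roch gives $\deg M-2(h^0(M)-1)\le2kr$. By lemma 2, $\deg M\le6kr+2$. Freeze $M$.

In both cases a step removes at least one of the values $n_i$. After at most $2k+1$ steps, $O(R)$ zeros are frozen and the remaining $n_i$ are all zero ($d=2$) or all equal ($d\ge3$). In the second case $|\deg D(y)|<N/2$ forces them to be zero as well. So $D(y)$ differs by a pullback from an effective divisor of degree $O(R)$. Hence $\deg A=O(R)$, and lemma 2 shows that $D(y)-A$ is a pullback. ∎

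From now on $W^\circ$ is as in lemma 3. We may assume $\deg A=O(R)$, since otherwise $\mu_a(K)$ vanishes on $W^\circ$. Put $T_0=\pi(\mathrm{supp}\,A)$.

## 5 Factorization

*Clusters.* Let $W'\to W^\times$ be étale. A *cluster* is an open and closed part $M$ of the relative divisor $Z_\xi\subset\tilde C\times W'$. The support of $\Phi_F(\Lambda)$ in $\tilde C^n\times W'$ splits according to whether the $i$-th point lies in $M$. This gives idempotents $e_M^{(i)}$ of $\mu_a(\mathbb V^{*n})$.

These idempotents are permuted by $S_n$ and commute with creation and annihilation in the other factors. On a created or annihilated pair, $e_M$ in one factor may be replaced by $e_{\sigma M}$ in the other. All of this follows by looking at supports. So they obey the tensor calculus of an idempotent endomorphism $e_M$ of $\mathbb V$ with adjoint $e_{\sigma M}$. The closed loop $\mathrm{tr}(e_M)$ commutes with all these operators.

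In particular, creation and annihilation inside $M\cup\sigma M$ define an action on $\mu_a(K)|_{W'}$. It is an action of $\mathfrak{sl}_{2k}$ if $M\cap\sigma M=\emptyset$, and of $\mathfrak{sp}_{2k}$ if $d=2$ and $M=\sigma M$. The actions belonging to a $\sigma$-stable partition of $Z_\xi$ commute, and their sum is the action of $\mathfrak g$.

**Lemma 4.** *Let the cluster $x$ be a simple zero. The summand of $\mu_a(K)$ with equally many points at $x$ and $\sigma x$ is canonically $Q\otimes\mu'$, where $\mu'$ is the summand with no points at $x$ or $\sigma x$. The operators at $x$ act on $Q$, and those of the other clusters act on $\mu'$.*

*Proof.* The function $F$ descends to $\tilde C^{(2)}\times\tilde C^{n-2}\times W'$. It is smooth where the first entry is $2x$. So the transposition of two points at $x$ has no invariants. With the Koszul sign this says $\wedge^2e_x=0$.

Next we show $\mathrm{tr}(e_x)=1$. Write $F_n$ for the function on $\tilde C^n\times W'$. Near a critical point whose last two entries are $(x,\sigma x)$, let $v$ be a local equation of the antidiagonal in these entries. Then $F_{n+2}=F_n+vv'$. As the zero is simple, $v$ and $v'$ are relative coordinates over $\tilde C^n\times W'$. By the Künneth formula, $\mathrm{tr}(e_x)$ is a universal scalar, computed from the function $vv'$ on the plane. A general $\xi$ has $2\bar N$ simple zeros, and their traces add up to $\dim\mathbb V=2\bar N$. So the scalar is $1$.

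Thus creation at $x$ followed by annihilation is the identity. For the opposite composite, insert the transposition of the old and the new point at $x$, and use the duality identities. It is the identity as well. Hence the summand with $m$ points at each of $x$ and $\sigma x$ is $\wedge^m\Lambda^k\otimes\wedge^m\Lambda^k\otimes\mu'$. ∎

On $W^\circ$, at a regular zero outside $T_0$, the summand in lemma 4 is all of $\mu_a(K)$. This follows from lemma 3.

*Jets.* Let $\mathfrak w\subset\pi_*\Omega_C^1$ be the bundle of forms of trace zero, so that $W=H^0(\mathbb P^1,\mathfrak w)$. By lemma 2, $W$ surjects onto the sections of $\mathfrak w$ over any effective divisor of degree $O(R)$.

Fix $\xi_0\in W^\circ$ and pass to the strict henselization there. For $b\in\mathbb P^1$ let $\bar Z_b$ be the part of $\bar Z_\xi$ specializing to $b$. Let $A_b$ be the part of $A$ above $b$, with class $a_b$. Define
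$$\beta_b(\xi)=\bigl(\bar Z_b,\ \xi|_{d(2k\bar Z_b+\pi_*A_b)}\bigr).$$
The target is the scheme of pairs consisting of a divisor and a jet of $\mathfrak w$ whose associated divisor $\bar Z$ contains it. For any set of $O(R)$ points $b$, *the product of the maps $\beta_b$ is smooth*. Indeed it is a base change of the evaluation map on jets, which is a surjection of vector bundles over the space of divisors.

Let $\mu_b$ be the summand of $\mu_{a_b}(K)$ on which all points specialize into the fibre over $b$. For $b\notin T_0$ it is a summand of $\mu_0(K)$, and its part of degree zero is $\Lambda$.

**Proposition 1.** *Near $\xi_0$ there is an isomorphism $\mu_a(K)\cong\bigotimes_b\mu_b$, compatible with the gradings and with the operators of all clusters. Each $\mu_b$ is the pullback of a complex under $\beta_b$.*

*Proof.* By lemma 4 we can split off the regular zeros outside $T_0$. The remaining tuples have degree $O(R)$. Near a critical tuple write $y=\sum y_b$, and put
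$$\alpha_b=\alpha(y_b)-a_b,\qquad\Delta_b=(d-\pi^*\pi_*)(D(y_b)-A_b).$$
The divisor $\Delta_b$ has class $d\alpha_b$. By lemma 2 it vanishes at all critical points in question.

Choose general points $p_0,\dots,p_g$ of $C$, with local parameters $\tau_l$. There are unique points $p_l'$ near $p_l$ and a unique function $f_b$ such that
$$\mathrm{div}f_b=\Delta_b+\sum_{l=1}^g(p_l'-p_l),\qquad f_b(p_0)=1 .$$
Let $F_b(y_b,\xi)$ be $-1/d$ times the sum of the residues of $f_b\xi$ near the fibre over $b$. It depends only on $y_b$ and on the restriction of $\xi$ to $d\,\pi_*(y_b+A_b)$. The residue theorem gives
$$F_b=-\frac1d\sum_{l=1}^g h_l\,\tau_l(p_l')\,\frac{\xi}{d\tau_l}(p_l),$$
with units $h_l$ that equal $1$ where $\Delta_b=0$.

The class of $\sum(p_l'-p_l)$ is $-d\alpha_b$, and $p\nmid d$. Hence $F_b=\langle\xi,G_b\,u(\alpha_b)\rangle$ for an invertible matrix $G_b$. Likewise $u(\sum\alpha_b)=\sum G_b'\,u(\alpha_b)$. All these matrices are the identity where the $\Delta_b$ vanish. Therefore
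$$F(y,\xi)=\sum_bF_b(y_b,\xi^{(b)}),$$
where $\xi^{(b)}$ is linear in $\xi$ and equals $\xi$ on the critical set.

Regard $F_b$ as a function on the bundle of jets along $d\,\pi_*(y_b+A_b)$. The map sending $(y,\xi)$ to the $y_b$ and the jets of the $\xi^{(b)}$ is smooth. Smooth base change and the Künneth formula identify $\Phi_F$ with the tensor product of the pullbacks of the $\Phi_{F_b}$. The same argument with one factor computes $\mu_b$. Taking direct images to $W$ gives the isomorphism.

Every choice above depends on $y$ only through the divisors $\Delta_b$. These do not change when points are permuted or a pair $x+\sigma x$ is added. So the isomorphism commutes with all operators.

Finally, critical tuples satisfy $\pi_*y_b\le2k\bar Z_b$. Hence the critical set over $b$, and its map to the jet bundle, are pulled back under $\beta_b$. ∎

## 6 Collisions

In this section $\mu=\mu_0(K)$. Where all zeros are regular, $\mu$ is the local system with stalk $Q^{\otimes\bar N}$. For $d=2$, the identification of a factor with $Q$ depends on the choice of $x$ in $\{x,\sigma x\}$. The two choices differ by an involution $\sigma$ of $Q$ that commutes with $\mathfrak g$.

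Since $\mu[g]$ is perverse, $\mathcal H^0(\mu)$ has no sections with nowhere dense support. So its stalks inject into the generic stalk. By the count of conditions in lemma 2, zeros fail to be simple in codimension one in only two ways.

*A double zero at a general point of $C$.* These $\xi$ form an irreducible divisor. By lemma 4, the general stalk of $\mathcal H^0(\mu)$ on it is $\Sigma'\otimes Q^{\otimes(\bar N-2)}$, for an $\mathfrak{sl}_{2k}$-submodule $\Sigma'\subset Q\otimes Q$. Local monodromy exchanges the two zeros, so $\Sigma'\subset\mathrm{Sym}^2Q$.

*A zero at a Weierstrass point, for $d=2$.* Here the general stalk is $\Sigma_1\otimes Q^{\otimes(\bar N-1)}$, for a $\mathfrak g$-submodule $\Sigma_1\subset Q$. By local monodromy it is fixed by $\sigma$. For $d\ge3$ put $\Sigma_1=Q$.

The module $Q\otimes Q$ is multiplicity free under $\mathfrak{sl}_{2k}$, and $Q$ is multiplicity free under $\mathfrak{sp}_{2k}$. So there are only finitely many possibilities for $\Sigma'$ and $\Sigma_1$, and each is determined by its character.

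We check that $\Sigma_1$ does not depend on the Weierstrass point. Take a local coordinate $s$ with $\sigma s=-s$. Let $\phi(s)$ be the monic equation of $D(y_b)$, of even degree $n$. The ideal $\mathcal I$ of the locus $\Delta_b=0$ is generated by the odd coefficients of $\phi$. We have $f_b=h\,\phi(s)/\phi(-s)$ with $h\equiv1$ modulo $\mathcal I$. Therefore
$$F_b\equiv-\tfrac12\mathrm{Res}\bigl(\xi\,\phi(s)/\phi(-s)\bigr)\pmod{\mathcal I^2}.$$
For $\xi=s^{2j}ds$ with $0\le j<n/2$, these residues generate $\mathcal I$ by Nakayama's lemma. So a linear substitution in the jet of $\xi$, equal to the identity modulo $\mathcal I$, turns the congruence into an equality. Hence the character of $\Sigma_1$ is the same at all Weierstrass points.

Let $\Sigma_s\subset\Sigma_1^{\otimes s}$ consist of the tensors that lie in $\Sigma'$ with respect to every pair of factors. They are symmetric.

**Lemma 5.** *The irreducible constituents of $\Sigma_s$ have level $O(1)$, uniformly in $s$.*

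*Proof.* An element of $\Sigma_{\bar N}$ defines a section of $\mathcal H^0(\mu)$ where all zeros are regular. By lemma 4 it extends to all $\xi$ with simple zeros. By construction it extends over the general points of the remaining divisors, and by perversity it then extends to $W^\times$. Lemma 1 and (1) give an injection $\Sigma_{\bar N}\hookrightarrow U_0$. So $\Sigma_{\bar N}$ is irreducible.

The ring $\mathcal R=\bigoplus\Sigma_s^*$ is a quotient of $\mathrm{Sym}\,\Sigma_1^*$ by quadrics. The line of degree zero in $Q$ is a point of $\mathrm{Proj}\,\mathcal R$. Its orbit $\mathrm{Gr}$ is the Lagrangian or the ordinary Grassmannian. Since $\mathcal R_{\bar N}$ is irreducible, every form of degree $\bar N$ vanishing on $\mathrm{Gr}$ is zero in $\mathcal R$. As $\mathrm{Gr}$ is cut out by quadrics, its ideal in $\mathcal R$ is nilpotent.

Thus $\mathcal R$ has a finite equivariant filtration by finitely generated modules over the coordinate ring of $\mathrm{Gr}$. So each constituent of $\Sigma_s$ lies in the tensor product of $Q^{\otimes m}$, with $m=O(1)$, and the module of highest weight $(s-m)\omega_k$. The latter module has level zero. ∎

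Let $\Gamma_t=S_t$ for $d\ge3$ and $\Gamma_t=\langle\sigma\rangle\wr S_t$ for $d=2$. The next lemma is proved in the appendix.

**Lemma 6.** *There are a constant $c_1\ge2$ and finite-dimensional $\mathfrak g\times\Gamma_t$-modules $\mathsf A_{j,t}$ with the following properties.*

1. *As a $\mathfrak g$-module, $\mathsf A_{j,t}$ is a summand of a multiple of $Q^{\otimes t}$. It vanishes for $t>c_1j$, and $\mathsf A_{1,t}$ vanishes unless $t=1,2$.*
2. *For every finite set $I$, the spaces $C^j(I)=\bigoplus_{J\subset I}\mathsf A_{j,J}\otimes Q^{\otimes(I\setminus J)}$ form a finite resolution*
$$0\to\Sigma_I\to Q^{\otimes I}=C^0(I)\to C^1(I)\to\cdots .$$
*Its differentials come from equivariant maps $\mathsf A_{j,J}\otimes Q^{\otimes(J'\setminus J)}\to\mathsf A_{j+1,J'}$ that do not depend on $I$.*

## 7 The induction

*Markings.* We use three kinds of families $S$ of divisors $M$ of degree $t$ on $C$:

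- (a) $S=C^{(t)}$, where $M$ is to consist of regular zeros over distinct points of $\mathbb P^1$;
- (b) $S=C^{(2)}$, where $M$ is to be disjoint from $\sigma M$ in $\tilde C$;
- (c) $S=|H|\subset C^{(2)}$, if $d=2$.

Let $T\supset T_0$ be a finite subset of $\mathbb P^1$. Put
$$\bar V=\{(\xi,M)\in W^\times\times S:\ M\le\mathrm{div}\,\xi\},\qquad f:\bar V\to S .$$
Let $\iota:V\to\bar V$ be the open part where $\xi\in W^\circ$, the stated condition holds, and $M$ is disjoint from $\mathrm{div}\,\xi-M$ and from $\pi^{-1}(T)$. Then $V\to W^\circ$ is étale and $M$ is a cluster.

In cases (b) and (c) the action of this cluster defines an idempotent $e$ commuting with $\mathfrak g$. It is the projection onto the isotypic components whose types occur in $(Q\otimes Q)/\Sigma'$, respectively in $Q/\Sigma_1$.

For a perverse sheaf $\mathcal G$ on $W^\circ$ and a constructible sheaf $\mathcal A$ on $S$ put
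$$\mathcal K=R\iota_*R\mathcal Hom(f^*\mathcal A,\mathcal G|_V),\qquad\mathcal K^e=R\iota_*(e\,\mathcal G|_V).$$
Their restrictions to $f^{-1}(M)$, extended by zero to $W^\times$, are denoted $\mathcal K_M$ and $\mathcal K^e_M$. These lie in ${}^pD^{\ge-t}$.

**Definition.** The perverse sheaf $\mu_a(K)[g]$ on $W^\circ$ is a *$T_0$-sheaf*. Suppose $\mathcal G$ is a $T$-sheaf. Then the perverse cohomology sheaves on $W^\circ$ of the following complexes are *$(T\cup\pi(M))$-sheaves*:

- $\mathcal K_M$, for any marking, any $\mathcal A$ and any $M\in S$;
- $\mathcal K_M^e$, for $M=2x$ with $\pi(x)\notin T$.

We only allow sets with $\tau:=|T\setminus T_0|\le R$.

By functoriality a $T$-sheaf is monodromic and carries the action of $\mathfrak g$. It also carries the operators of all clusters that avoid the fibres over $T$. Indeed, near $f^{-1}(M)$ a cluster avoiding the fibres through $M$ is disjoint from the marked cluster, so its operators commute with $e$. This makes the recursive definition meaningful.

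**Lemma 7.** *Near each $\xi_0\in W^\circ$ a $T$-sheaf has the form*
$$\mathcal G\cong\beta_T^*\mathcal G_T\otimes\bigotimes_{b\notin T}\mu_b,\qquad\beta_T=(\beta_b)_{b\in T},$$
*compatibly with the degree and with the operators away from $T$. The degrees occurring in $\mathcal G_T$ are $O(R)$.*

*Proof.* For $\mu_a(K)[g]$ this is proposition 1. For the recursive step put $T'=T\cup\pi(M)$, and absorb the factors at $T'\setminus T$ into the first factor. Near $(\xi_0,M)$, the spaces $\bar V$ and $V$, the map $f$ and the idempotent $e$ are all pulled back under $\beta_{T'}$.

The other factors are constant, except at $O(R)$ irregular points. The maps $\beta_b$ at those points are smooth jointly with $\beta_{T'}$. By smooth base change and the Künneth formula, the operation changes only the first factor. The same holds for perverse cohomology, because the other factors are perverse up to shift. ∎

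Let $s=\dim\mathrm{supp}\,\mathcal G$. Then $\mathcal G$, $\mathcal K$ and $\mathcal K^e$ lie in $D^{\ge-s}$ for the ordinary $t$-structure. In two situations we gain a degree.

**Lemma 8.** *Consider a marking of type (b) or (c).*

1. *If $\mathcal A=\Lambda_Z$ for a proper closed subset $Z\subset S$, then $\mathcal K\in D^{\ge1-s}$.*
2. *There is $M=2x\in S$, with $\pi(x)\notin T$, such that $\mathcal K^e_M|_{W^\circ}\in D^{\ge1-s}$.*

*Proof.* By lemma 7 the support of $\mathcal G$ is locally a preimage under $\beta_T$. By lemma 2 the map $(\beta_T,f)$ is smooth on $V$. So $f^{-1}(Z)$ meets the support in dimension less than $s$. This proves 1.

For 2, take $x$ general in case (b). In case (c) take one of the $2g+2$ Weierstrass points not lying over $T$. First replace $\mathcal G$ by $\mu=\mu_0(K)$. The fibre $f^{-1}(M)$ is irreducible, and $\bar V$ is smooth along it. By the definition of $e$, the sheaf $\mathcal H^0(e\mu)$ vanishes at the general point of this fibre. So a section of $\iota_*\mathcal H^0(e\mu)$ on a connected étale neighbourhood of any point of the fibre vanishes on a dense open set, and is therefore zero. Thus $\mathcal K_M^e(\mu)\in D^{\ge1}$.

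The same holds for the summand $\mu_b$, where $b=\pi(x)$. By lemma 7, locally $\mathcal G=\mathcal G'\otimes\mu_b$ and $\mathcal K^e_M(\mathcal G)=\mathcal G'\otimes\mathcal K^e_M(\mu_b)$. Here $\mathcal G'$ is a summand of $\mathcal G$, so it lies in $D^{\ge-s}$. ∎

Let $U=U_\lambda$ have level greater than $c_2R$, for a sufficiently large constant $c_2$. A subscript $U$ denotes the isotypic component.

**Proposition 2.** *Let $\mathcal G$ be a $T$-sheaf with support of dimension $s$. If*
$$j+s\le i\qquad\text{and}\qquad j+g+\tau+4c_1(i+1)<R,$$
*then $H^j(W^\circ,\mathcal G)_U=0$.*

*Proof.* We use induction on $i$. The group vanishes if $j<-s$. So we may assume $j\ge-s$, and in particular $i\ge0$.

*First step.* Let $\mathcal L$ be one of the complexes $\mathcal K$ and $\mathcal K^e$, and let $M$ be allowed for it in the definition. Suppose $\mathcal L_M|_{W^\circ}\in D^{\ge\eta-s}$, where $\eta\in\{0,1\}$. We claim
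$$\bigl((R^{j-h}f_*\mathcal L)_M\bigr)_U=0\qquad\text{if }\ h\ge0,\ \ h+\eta\ge1,\ \ t\le2c_1(h+\eta).\tag{2}$$

For $h>i$ this holds because $j-h<-s$. Otherwise $t\le2c_1(i+1)$, and so $\tau+t<R$. The map $f$ is a $\mathbb G_m$-torsor followed by a proper map, and $\mathcal L$ is monodromic. Hence the stalk equals $H^{j-h}(W^\times,\mathcal L_M)$. This injects into the cohomology of $W^\circ$, because $\mathcal L_M\in{}^pD^{\ge-t}$ and $j-h<-t-(g-R)$.

It remains to treat $H^{j'}(W^\circ,\mathcal G')_U$, where $\mathcal G'={}^pH^m(\mathcal L_M)$, $m\ge-t$ and $j'=j-h-m$. By lemma 10 of the appendix, the support of $\mathcal G'$ has dimension $s'\le s-\eta+m$. Therefore
$$j'+s'\le i-(h+\eta),\qquad j'+\tau'\le j+\tau+2t\le j+\tau+4c_1(h+\eta).$$
The induction hypothesis for $i-(h+\eta)$ applies, and (2) follows.

*Second step.* Let $p_t:V_t\to W^\circ$ parametrize $t$ ordered regular zeros on $C$ over distinct points of $\mathbb P^1\setminus T$. This map is étale and affine. By lemma 7, $p_t^*\mathcal G=Q^{\otimes t}\otimes\mathcal G_t$ for a perverse sheaf $\mathcal G_t$. Lemma 6 gives a complex of perverse sheaves
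$$\mathcal C^m=\bigoplus_t\bigl(Rp_{t*}(\mathsf A_{m,t}\otimes\mathcal G_t)\bigr)^{\Gamma_t},\qquad\mathcal C^0=\mathcal G .$$

We check on costalks that $\mathcal C^\bullet_U$ is exact. For $\xi\in W^\circ$ let $I$ be the set of regular points of $\bar Z_\xi$ outside $T$. The cohomology of $i_\xi^!\mathcal G$ is $\mathsf H\otimes Q^{\otimes I}$, where the degrees occurring in $\mathsf H$ are $O(R)$. On costalk cohomology the complex becomes $\mathsf H\otimes C^\bullet(I)$, which resolves $\mathsf H\otimes\Sigma_I$. By lemma 5 all constituents of this module have level $O(R)$. So $U$ does not occur in it.

The terms of $\mathcal C^{h+1}$ with $h\ge1$ have $t\le2c_1h$. Apply (2) to the marking (a), with $\mathcal A$ the direct image of $\Lambda$ from $C^t$. The Leray spectral sequence gives $H^{j-h}(V_t,p_t^*\mathcal G)_U=0$. By lemma 6, $H^{j-h}(W^\circ,\mathcal C^{h+1})_U=0$ for all $h\ge1$. Hence
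$$H^j(W^\circ,\mathcal G)_U\longrightarrow H^j(W^\circ,\mathcal C^1)_U\tag{3}$$
is injective.

*Last step.* We show that (3) is zero. Let $\gamma$ be a class in its source, and consider a marking of type (b) or (c). The complex $\mathcal K^e$ is a summand of $\mathcal K$ for $\mathcal A=\Lambda$. By (2), $(R^mf_*\mathcal K^e)_U=0$ for $m<j$. So over every open subset of $S$, the class $e\gamma$ is the same as a section of $R^jf_*\mathcal K^e$.

By lemma 8.2 and (2), the germ of this section at some point $2x$ vanishes. So $e\gamma$ vanishes over the complement of a proper closed subset $Z\subset S$. It therefore comes from cohomology with supports in $f^{-1}(Z)$. The $U$-part of that group is zero, by lemma 8.1 and (2). Hence $e\gamma=0$ on $V$.

It follows that for $t=1,2$ the pullback of $\gamma$ to $V_t$ lies in $\Sigma_t\otimes H^j(V_t,\mathcal G_t)$. The first differential of lemma 6 kills $\Sigma_t$. So $\gamma$ maps to zero under (3), and $\gamma=0$. ∎

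*Proof of theorem 1.* Since $|\lambda|\le kN$, we can take $R=\lfloor c_3|\lambda|\rfloor$ with $c_3$ so small that $R\le\varepsilon g$ and $|\lambda|>c_2R$. If $R<3$, the assertion follows from perversity once $c$ is small.

Otherwise fix $a\in X$ and apply proposition 2 to $\mu_a(K)[g]$. It gives $H^i(W^\circ,\mu_a(\delta_\lambda))=0$ whenever $i+4c_1(i+1)<R$. The complement of $W^\circ$ has codimension at least $R$, so the same holds on $W^\times$. By lemma 1, $H^i(i_a^!\delta_\lambda)=0$. As $\delta_\lambda$ is Verdier self-dual, $\mathcal H^{-i}(\delta_\lambda)_a=0$. ∎

## 8 Betti numbers

Write $b(Y)$ for the sum of the Betti numbers of $Y$. The following proof uses the specialization principle of Wan and Zhang [WZ].

**Lemma 9.** *Let $Y=\prod_{i=1}^rC^{(n_i)}$, with $r\le2k+2$, $n_i\le N$ and $n=\sum n_i\ge2g-1$. Every fibre of $Y\to\mathrm{Pic}^n(C)$ has $b\le e^{O(g)}$.*

*Proof.* The fibre over $L$ is finite and flat over $|L|=\mathbb P^\nu$, where $\nu=n-g$. Given a full flag in $|L|$, let $Y_m$ be the preimage of $\mathbb P^m$. It is a local complete intersection, so $\Lambda[m]$ is perverse on it. The open part $Y_m^\circ=Y_m\setminus Y_{m-1}$ is affine. For a general flag, Artin vanishing and Deligne's weak Lefschetz theorem [K, appendix] give
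$$b(Y_m)\le2b(Y_{m-1})+\dim H^m_c(Y_m^\circ).$$

Now let $L$ and the flag vary. The $Y_m^\circ$ form an affine family with smooth total space over a smooth base. By Artin vanishing, the sheaf with stalks $H_c^m(Y_m^\circ)$ has no sections with nowhere dense support. So its stalks inject into the generic stalk. It therefore suffices to bound all $b(Y_m)$ when both $L$ and the flag are generic.

In that case $Y_m$ is smooth. To see this, consider the covectors on $C^{(n)}$ killed by the differential of $Y\to C^{(n)}$. Over a divisor with $s$ distinct points they form a space of dimension at most $n-s$. So altogether they form a cone of dimension at most $n$, and its part over $L$ has dimension at most $\nu$.

None of these covectors over $L$ is a nonzero conormal vector to $|L|$. Indeed, the points of $Y$ all of whose entries lie in one canonical divisor form a set of dimension at most $g-1$. So we obtain a family of dimension at most $\nu-1$ of pairs, each a point and a hyperplane through it. For $\mathbb P^m$ to contain the point and lie in the hyperplane is a condition of codimension $\nu$. A generic flag avoids all these pairs.

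The Lefschetz theorem and Poincaré duality now give $b(Y_m)\le|\chi(Y_m)|+4b(Y_{m-1})$. Moreover
$$\chi(Y_m)=\int_Yc(T_Y)\,[Y_\nu]\Bigl(\frac x{1+x}\Bigr)^{\nu-m},\qquad x=\sum x_i .$$
We evaluate this with Macdonald's generators $x_i$ and $\zeta_{il}$ of $H^*(C^{(n_i)})$ [M]. Every monomial in them integrates to $0$ or $\pm1$, and
$$c(T_Y)=\prod_i(1+x_i)^{n_i-2g+1}\prod_{l=1}^g(1+x_i-\zeta_{il}\zeta_{i,l+g}),\qquad[Y_\nu]=\pm\prod_{l=1}^{2g}\sum_i\zeta_{il}.$$
In each of the three factors of the integrand, the absolute values of the coefficients up to the top degree add up to $e^{O(g)}$. Hence $|\chi(Y_m)|\le e^{O(g)}$, and the lemma follows. ∎

Since $\wedge^N\delta_C$ is a skyscraper sheaf up to constant summands, each $\delta_\lambda$ in (1) is a translate of a summand of the direct image of $\Lambda_Y[n]$, for some $Y$ as in lemma 9. Hence its stalks and its global cohomology have total dimension $e^{O(g)}$.

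## 9 Fourier transform and moments

We return to $\mathbb F_q$ and normalize $\mathbb V$ to be pure of weight zero. For $d\ge3$ only the weights with $\sum\lambda_i=0$ are used. The class number $h$ satisfies $h\ge(\sqrt q-1)^{2g}$.

*Weyl sums.* Let $m_\lambda$ be the trace of Frobenius on $\delta_\lambda$ at $a$, minus the mean of this trace over $\mathrm{Pic}^0(C)(\mathbb F_q)$. Constant summands of $K$ do not contribute to such a difference. So orthogonality of characters and (1) give
$$\mathcal M_a(z)=\sum_\lambda m_\lambda\,\mathrm{ch}\,U_\lambda(z),$$
where characters are written in the monomials $z^y$. Theorem 1, section 8 and Deligne's bounds [D] give
$$|m_\lambda|\le e^{O(g)}\bigl(q^{(1-c|\lambda|)/2}+q^{-g/2}\bigr).\tag{4}$$
The second term bounds the mean, since the global cohomology of $\delta_\lambda$ lies in degrees at most $g$.

For a $\mathcal W_0$-invariant function $\varphi$, holomorphic on $|z_i|\le2$, put
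$$J(\varphi)=\sum_{w\in\mathcal W/\mathcal W_0}w\bigl(z^{1-g}\varphi/\mathcal D\bigr).$$
This is an alternating function divided by the Weyl denominator, so it is holomorphic for $\frac12\le|z_i|\le2$. Apply the maximum principle on the annuli $\rho_i^{-1}\le|z_i|\le\rho_i$, with distinct $\rho_i\in(1,2)$. On their distinguished boundary all $w\mathcal D$ are bounded below. Hence
$$|J(\varphi)(z)|\le e^{O(g)}\sup|\varphi|\qquad\text{for }|z_i|=1.\tag{5}$$

Let $s_\lambda$ be the part of $\mathrm{ch}\,U_\lambda$ of lowest degree $|\lambda|$. Weyl's character formula reads $z^{1-g}\,\mathrm{ch}\,U_\lambda=J(s_\lambda)$. In the resulting expression for $\mathcal D\cdot\mathrm{ch}\,U_\lambda$, the terms with $w\ne1$ have degree at least $g$. So for $\mathcal S=\sum m_\lambda s_\lambda$ we have
$$z^{1-g}\mathcal M_a=J(\mathcal S),\qquad\mathcal S=\mathcal D\mathcal M_a\ \text{ in degrees below } g.\tag{6}$$

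*The Euler product.* Let $\tilde{\mathcal E}_a$ be the series $\mathcal E_a$ without the condition $\deg D(y)=0$. It is an Euler product over the closed points $v$ of $\mathbb P^1$. For $d\ge3$, $\mathcal E_a$ is its average under $z_i\mapsto\theta z_i$, $z_{k+i}\mapsto\theta^{-1}z_{k+i}$, with $|\theta|=1$. Write zeta functions in the variable $q^{-s}$, and put
$$\zeta(z)=\prod_i\zeta_{\mathbb P^1}(z_i^2/q)\prod_{i<j}\zeta_C(z_iz_j/q)\quad(d=2),\qquad\zeta(z)=\prod_{i\le k<j}\zeta_C(z_iz_j/q)\quad(d\ge3).$$
The factors of $\tilde{\mathcal E}_0$ and $\zeta$ at $v$ agree in degrees below $3\deg v$. For $|z_i|\le q^{1/8}$ their quotient is thus $1+O(q^{-9\deg v/8})$. For large $q$ we get
$$\tilde{\mathcal E}_0=\zeta\cdot\bigl(1+O(q^{-1/8})\bigr).\tag{7}$$

The series $\tilde{\mathcal E}_a$ differs from $\tilde{\mathcal E}_0$ in at most $\deg A$ Euler factors, each by a bounded amount. The factor $\mathcal D$ removes the poles of $\zeta$. By Weil's theorem, $\mathcal D\mathcal E_a$ is holomorphic and bounded by $e^{O(g)}$ for $|z_i|\le q^{1/8}$.

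*Proof of theorem 2.* Let $y$ be a tuple of degree at most $\varepsilon g$. By lemma 2 and the minimality of $A$, we have $\alpha(y)=a$ if and only if $D(y)-A$ is a pullback. So in degrees $n\le\varepsilon g$, the coefficients of $\mathcal M_a$ and $\mathcal E_a$ differ only by the contribution of $\Omega\setminus\Omega'$. This is at most $e^{O(g)}q^{n/2}/h$. By (6) the same bound compares $\mathcal S$ and $\mathcal D\mathcal E_a$.

In degrees above $\varepsilon g$, the terms of $\mathcal S$ are bounded by (4), and those of $\mathcal D\mathcal E_a$ by Cauchy's inequality. Altogether
$$|\mathcal S-\mathcal D\mathcal E_a|\le e^{O(g)}q^{-2\delta g}\qquad\text{for }|z_i|\le2,$$
for some $\delta>0$. Apply (5) and (6), and choose $q_0$ so that $q^{\delta g}$ absorbs the factors $e^{O(g)}$. ∎

*Proof of corollary 1.* We have
$$\log\bigl((1-x)\zeta_C(x/q)\bigr)=\sum_{m\ge1}\bigl(q^{-m}\#C(\mathbb F_{q^m})-1\bigr)\frac{x^m}m .$$
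The bracket is at most $\min(2d,\,3gq^{-m/2})$ in absolute value. With (7), this gives $\log(\mathcal D\mathcal E_0)=O(\log\log g)$ for $|z_i|\le1+1/\log g$.

Now consider the torus $z_i=e^{\theta_i}$, $|\theta_i|=i/g$. On it $\mathcal D\mathcal E_0=\mathfrak e\,(1+O((\log g)^{O(1)}/g))$, also after applying $w$. There $z^{1-g}=O(1)$ and $1/w\mathcal D=O(g^\kappa)$, where $\kappa$ is the number of factors of $\mathcal D$. By the maximum principle,
$$J(\mathcal D\mathcal E_0)(1)=\mathfrak e\,\bigl(\dim U_0+O(g^{\kappa-1}(\log g)^{O(1)})\bigr).$$
Weyl's dimension formula for $U_0$ gives the stated constants.

For the last assertion, note that $\tilde{\mathcal E}_a/\tilde{\mathcal E}_0$ has no terms of degree below $\deg A/d$, by the minimality of $A$. It is bounded by $e^{O(\deg A)}$ for $|z_i|\le q^{1/8}$. Hence it is $O(q^{-\delta\deg A})$ for $|z_i|\le2$, after adjusting $\delta$ and $q_0$. The same torus gives $J(\mathcal D\mathcal E_a)(1)=O(q^{-\delta\deg A}\mathfrak e\,g^\kappa)$. The error in theorem 2 is admissible because $\deg A<g+d$. ∎

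## 10 Appendix

*Proof of lemma 6.* We pass between polynomial functors and representations of symmetric groups, as in [SS]. Let $\mathcal R$ be the ring of lemma 5, let $\rho$ be its Castelnuovo–Mumford regularity, and put $Y=\mathrm{Proj}\,\mathcal R$. For a vector space $E$ of dimension $m$ consider the Segre product
$$\mathcal R(E)=\bigoplus_s\mathcal R_s\otimes\mathrm{Sym}^sE .$$
It is a quotient of $\mathrm{Sym}(\Sigma_1^*\otimes E)$ by quadrics.

Its regularity is bounded independently of $m$. Indeed, in degrees $s>\rho$ it agrees with $H^0(Y\times\mathbb P^{m-1},\mathcal O(s,s))$. By the Künneth formula, a nonzero group $H^i(\mathcal O(s,s))$ with $i>0$ has either $s\ge0$ and $s+i<\rho$, or $s\le-m$ and $s+i<\dim Y$.

So the $j$-th term of the minimal free resolution is generated in degrees at most $j+O(1)$, and in degree $2$ for $j=1$. The resolution can be chosen $\mathfrak g$-equivariant and functorial in $E$. Take $E=\Lambda^I$, pass to the weight space $(1,\dots,1)$, and dualize. This gives a resolution of the required shape with $\Sigma_1$ in place of $Q$. Its generators are subquotients of the Koszul complex, which gives assertion 1.

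Finally write $Q=\Sigma_1\oplus Q''$. For each partition $I=I'\sqcup I''$, tensor the resolution for $I'$ with one copy of the acyclic complex $[Q''\xrightarrow{\mathrm{id}}Q'']$ for each element of $I''$. The sum over all partitions is the required resolution. It is $\Gamma$-equivariant because $\sigma$ is trivial on $\Sigma_1$ and preserves $Q''$. ∎

**Lemma 10.** *If $\mathcal L\in D^{\ge-s}$, then $\dim\mathrm{supp}\,{}^pH^m(\mathcal L)\le s+m$ for all $m$.*

*Proof.* Let $s'$ be the maximum of $\dim\mathrm{supp}\,{}^pH^m(\mathcal L)-m$, attained at $m$. The lower perverse cohomology sheaves have supports of smaller dimension. So they vanish at the generic point of a component of dimension $s'+m$. At that point $\mathcal H^{-s'}(\mathcal L)\ne0$. Hence $s'\le s$. ∎
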